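\documentclass[a4paper,english]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper, portrait, margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lc}{\mathcal{L}_c}
\newcommand{\Dx}{{\Delta x}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\allowdisplaybreaks

\title{Stability and second-order front tracking for systems of \\ conservation laws in the Kolmogorov and Wasserstein distances}
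\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every strictly hyperbolic system of conservation laws in one space dimension, we show that entropy solutions of small total variation depend Lipschitz continuously on their data in the Kolmogorov distance, the maximum distance between primitives. The Lipschitz constant is independent of time. For systems with genuinely nonlinear or linearly degenerate fields, such as the Euler equations, we then construct a front tracking method with $O(N\log N)$ fronts whose error is $O(N^{-2}\log N)$ in the Kolmogorov and 1-Wasserstein distances. Up to logarithms, no piecewise constant approximation can do better.
\end{abstract}

\section{Introduction}\label{sec:intro}

We study the system of $n$ conservation laws
\begin{equation}\label{eq:cl}
\begin{split}
u_t+f(u)_x=0,&\qquad x\in\R,\ t>0,\\
u(x,0)=u_0(x),&
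\end{split}
\end{equation}
where $u$ takes values near a fixed state $u^*\in\R^n$ and $u_0$ has small total variation. The flux is smooth and strictly hyperbolic: $A(u)=Df(u)$ has real eigenvalues $\lambda_1(u)<\dots<\lambda_n(u)$, with unit right eigenvectors $r_i(u)$. By a theorem of Bianchini and Bressan \cite{BB05}, \eqref{eq:cl} generates a semigroup of entropy solutions which is Lipschitz continuous in $L^1$. For the numerical method we also use Lax's hypothesis
\begin{equation}\label{eq:H}\tag{H}
\text{each field is genuinely nonlinear } (\nabla\lambda_i\cdot r_i>0)\text{ or linearly degenerate }(\nabla\lambda_i\cdot r_i\equiv0).
\end{equation}
Our results concern the much weaker \emph{Kolmogorov norm}
\begin{equation}\label{eq:K}
\|w\|_K=\sup_{x\in\R}\Big|\int_{-\infty}^x w(y)\,dy\Big|,\qquad w\in L^1(\R;\R^n).
\end{equation}

\begin{maintheorem}
Any two entropy solutions of \eqref{eq:cl} with small total variation and $u_0-v_0\in L^1$ satisfy
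\[
\|u(t)-v(t)\|_K\leq C\|u_0-v_0\|_K\qquad\text{for all }t\geq0 .
\]
If moreover \eqref{eq:H} holds and $u_0$ varies only on a bounded interval, then a front tracking method with $O(N\log N)$ fronts approximates $u(t)$ with error $O(N^{-2}\log N)$, both in the Kolmogorov distance and in the 1-Wasserstein distance.
\end{maintheorem}

\noindent The precise statement is Theorem~\ref{thm:main}. Solem \cite{Sol18} proved that front tracking is second-order accurate in the 1-Wasserstein distance $W_1$ for a scalar law with convex flux and one-sided Lipschitz data. The theorem shows that, up to logarithms, this holds for systems, with arbitrarily many interacting waves and no one-sided condition. For a positive conserved quantity, such as the density of a gas, we obtain the same rate in every Wasserstein distance $W_p$, $1\leq p\leq\infty$.

\subsection{The Wasserstein and Kolmogorov distances}

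Weak norms were brought into the error analysis of scalar conservation laws by Tadmor and Nessyahu \cite{Tad91,NT92}. They used the dual equation to prove Lipschitz stability in $W_1$ (the $\Lip'$ norm) for convex fluxes and $\Lip^+$ bounded data. The resulting first-order rate for monotone schemes is optimal \cite{RSS19}, although it improves to second order for decreasing step data \cite{FS16}. Scalar laws also have contraction properties in $W_\infty$ \cite{CDL06} and, for the derivatives of monotone solutions, in every $W_p$ \cite{BBL05}. Jourdain and Reygner \cite{JR16} obtained stability estimates of the latter kind for diagonal systems with monotone data.

For general systems the Lipschitz theory is an $L^1$ theory \cite{BCP00,BLY99,BB05}. The dual equation has been used to prove uniqueness for special systems \cite{LX93}. However, a $\Lip^+$ bound is in general not preserved by a system, since colliding shocks can emit centred rarefaction waves. Without such a bound, Lipschitz stability in $W_1$ fails already for Burgers' equation. Indeed, for $a,d>0$, the data $u_0=a\,\sgn(x)$ and $v_0=u_0\one_{\{|x|>d\}}$ give
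\begin{equation}\label{eq:burgers}
W_1(u(t),v(t))=ad^2+a^2d\,t .
\end{equation}

This is why we work with \eqref{eq:K}, which controls $W_1$ on bounded intervals. The primitive $U$ of $u$ solves $U_t+f(U_x)=0$. For $n=1$ this is a Hamilton--Jacobi equation, and stability in $\|\cdot\|_K$ is its comparison principle. Karlsen and Risebro \cite{KR02} obtained second-order accuracy of scalar front tracking in this norm. For $n\geq2$ the equations for $U$ are coupled through the first derivatives and there is no comparison principle. To our knowledge, no Lipschitz estimate in a norm of order $-1$ has been published for general systems, even under \eqref{eq:H}.

\subsection{Front tracking for systems and convergence rates}

Front tracking goes back to Dafermos \cite{Daf72}. It was extended to $2\times2$ systems by DiPerna \cite{DiP76} and to $n\times n$ systems by Bressan \cite{Bre92} and Risebro \cite{Ris93}. Its $L^1$ error is of first order in the discretization parameter \cite{Bre00,HR15}. Glimm's scheme has $L^1$ error $o(\sqrt{\Dx}\,|\log\Dx|)$ \cite{BM98}. The second-order results that we know of for discontinuous solutions \cite{Luc86,KR02,FS16,Sol18} all concern scalar equations.

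Besides stability, systems present a second difficulty. A scalar front tracking solution never gains fronts, whereas for a system every collision may create new ones. When two rarefaction fans with $N$ fronts each cross in a $3\times3$ system, they generate about $N^2$ waves, whose total strength does not tend to zero with $N$. These waves cannot be discarded. If all of them are kept, an error $N^{-2}$ is only of first order in the number of fronts.

We therefore remove fronts whenever too many have about the same size, and do so conservatively. A single such step removes $N$ fronts. Since \eqref{eq:K} is a maximum norm, it costs no more than the removal of one. The jump of a removed front is shared between two neighbours, as in the cloud-in-cell method \cite{BF69}, and the grouping by dyadic size resembles the quantile algorithm of Munro and Paterson \cite{MP80}.

Section~\ref{sec:result} describes the method and states the main theorem. The stability estimate is proved in Section~\ref{sec:stab} and the convergence rate in Section~\ref{sec:rate}. Section~\ref{sec:conclude} discusses what remains open.

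\section{Front tracking, weak distances and main theorem}\label{sec:result}

\subsection{Entropy solutions}

Constants $C,c>0$ depend only on $f$ and $u^*$, unless stated otherwise. Let
\[
\D_\delta=\{u\in BV(\R;\R^n):\ u(-\infty)=u^*,\ \TV(u)\leq\delta\}.
\]
This set is convex. We recall Theorem~1 of \cite{BB05}, together with the finite propagation speed established in Sections~12--13 there.

\begin{theorem}[Bianchini--Bressan]\label{thm:BB}
Let $\delta$ be small and $u_0,v_0\in\D_\delta$. For $\epsilon>0$ the system $u_t+f(u)_x=\epsilon u_{xx}$ has a unique global solution $S^\epsilon_tu_0\in\D_{C\delta}$, and
\[
\|S^\epsilon_tu_0-S^\epsilon_tv_0\|_{L^1}\leq C\|u_0-v_0\|_{L^1}.
\]
As $\epsilon\to0$, $S_t^\epsilon u_0$ converges in $L^1_{\rm loc}$ to a weak solution $S_tu_0=S^0_tu_0$ of \eqref{eq:cl}. The limit is a semigroup which obeys the same bounds, is $L^1$-Lipschitz in time and has finite propagation speed. Under \eqref{eq:H} it gives the usual entropy solutions, and in particular Lax's solution of the Riemann problem.
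\end{theorem}

We fix a number $\hat\lambda\geq1$ which bounds the propagation speed and all wave speeds near $u^*$.

\subsection{The front tracking method}\label{sec:method}

Assume \eqref{eq:H}. Let $\sigma\mapsto\Psi_i(\sigma)(u)$ be Lax's $i$th wave curve, parametrized by arc length, with tangent $r_i(u)$ at $\sigma=0$. In a genuinely nonlinear field, $\sigma>0$ corresponds to a rarefaction. The strengths $\sigma(u,J)=(\sigma_1,\dots,\sigma_n)$ of a small jump $J\in\R^n$ with left state $u$ are defined by
\[
u+J=\Psi_n(\sigma_n)\circ\dots\circ\Psi_1(\sigma_1)(u).
\]
The map $\sigma$ is $C^2$, and $|\sigma(u,J)|$ is comparable to $|J|$; see \cite[Ch.~5]{Bre00}.

Let $u_0\in\D_\delta$ be constant on each side of $[0,L]$. Fix a large integer $N$ and set
\[
h=1/N,\qquad \rho=h^3,\qquad I_t=[-\hat\lambda t,\,L+\hat\lambda t].
\]
At each time the approximation is a finite ordered list of \emph{fronts}. A front $\alpha$ has a position $x_\alpha\in I_t$, a jump $J_\alpha\in\R^n$ (possibly zero) and a family $i_\alpha\in\{1,\dots,n\}$. Positions are nondecreasing along the list, which represents the function
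\[
w=u^*+\sum_\alpha J_\alpha\one_{\{x>x_\alpha\}} .
\]
The left state of $\alpha$ is $u_\alpha=u^*+\sum_{\beta<\alpha}J_\beta$, its strengths are $\sigma^\alpha=\sigma(u_\alpha,J_\alpha)$, and its speed is
\begin{equation}\label{eq:speed}
s_\alpha=\text{the $i_\alpha$th eigenvalue of }\int_0^1A(u_\alpha+\theta J_\alpha)\,d\theta .
\end{equation}
A front need not be an elementary wave. The discrepancy is measured by its \emph{excess}
\[
e_\alpha=\sum_{j\neq i_\alpha}|\sigma^\alpha_j|+(\sigma^\alpha_{i_\alpha}-h)^+ ,
\]
where the last term is omitted if the field $i_\alpha$ is linearly degenerate. The \emph{size} of $\alpha$ is $a_\alpha=|J_\alpha|+\rho$. Two fronts belong to the same \emph{class} if they have the same family and the same value of $\lfloor\log_2a_\alpha\rfloor$. We write $V=\sum_\alpha|J_\alpha|$.

To start, divide $[0,L]$ into at most $2N$ intervals of length at most $hL$, in the interior of each of which $u_0$ has variation at most $h\,\TV(u_0)$. Replace $u_0$ by its average on each interval, and call the result $w_0$. Then
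\begin{equation}\label{eq:init}
\TV(w_0)\leq\TV(u_0),\qquad \|w_0-u_0\|_K\leq Lh^2\,\TV(u_0).
\end{equation}
The jumps of $w_0$ form the initial list. We assign all of them to the first family.

The list is modified by three instantaneous operations. At every step we perform the first one that applies.

\begin{itemize}
\item[(T)] \emph{Thinning.} Suppose that a class contains at least $9N$ fronts. Group its first $9N$ members, in the order of the list, into $3N$ triples $\alpha<\beta<\gamma$. Select $N$ triples such that
\begin{equation}\label{eq:good}
x_\gamma-x_\alpha\leq h|I_t|,\qquad \sum_{\alpha\leq\nu\leq\gamma}|J_\nu|\leq hV,
\end{equation}
where the sum includes fronts of all classes. This is possible because the triples span disjoint blocks of the list, so that each condition fails for fewer than $N$ of them. In each selected triple write $x_\beta=(1-\theta)x_\alpha+\theta x_\gamma$ with $\theta\in[0,1]$. Add $(1-\theta)J_\beta$ to $J_\alpha$, add $\theta J_\beta$ to $J_\gamma$, and delete $\beta$.

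\item[(S)] \emph{Splitting.} Suppose that $e_\alpha>\rho$. Solve the Riemann problem with states $u_\alpha$ and $u_\alpha+J_\alpha$. Cut each rarefaction into pieces of strength $h$ followed by a last piece of strength at most $h$. Replace $\alpha$ by the resulting shocks, contact discontinuities and pieces, all placed at $x_\alpha$, each with its own family. The first outgoing front of family $i_\alpha$ is regarded as the continuation of $\alpha$ (with zero jump if $\sigma^\alpha_{i_\alpha}=0$). The others are called \emph{new}.

\item[(C)] \emph{Collision.} Suppose that $\alpha<\beta$ are adjacent, $x_\alpha=x_\beta$ and $s_\alpha\geq s_\beta$. By strict hyperbolicity, $i_\alpha\geq i_\beta$. If $i_\alpha>i_\beta$, exchange the two fronts in the list without changing their jumps. If $i_\alpha=i_\beta$, merge them into one front with jump $J_\alpha+J_\beta$.
\end{itemize}

When no operation applies, the fronts move with the speeds \eqref{eq:speed} until two of them meet. Fronts at the same point then separate at once, so this takes a positive time. This defines $w(t)$.

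The Wasserstein distances compare functions of equal mass. With $u(t)=S_tu_0$, the mass defect
\[
m(t)=\int_\R(w(t)-u(t))\,dx=\int_\R(w(t)-u_0)\,dx+t\big(f(u_0(+\infty))-f(u^*)\big)
\]
can be computed without knowing $u$. The output of the method is
\begin{equation}\label{eq:output}
u^N(t)=w(t)-m(t)\,\one_{I_t}/|I_t| .
\end{equation}

\subsection{The distances in one dimension}

If $u-v\in L^1(\R;\R^n)$ has integral zero, we set
\[
W_1(u,v)=\int_\R\Big|\int_{-\infty}^x(u-v)\,dy\Big|\,dx .
\]
For nonnegative scalar functions of equal mass $M$ on a bounded interval, $W_p(u,v)$ is the $L^p(0,M)$ distance between the pseudo-inverses of their primitives. The two definitions agree when $p=1$; see \cite{Vil03}.

\begin{lemma}\label{lem:dist}
Let $u-v\in BV$ have integral zero and vanish outside a bounded interval $I$. Then
\[
W_1(u,v)\leq|I|\,\|u-v\|_K,\qquad \|u-v\|_{L^2}^2\leq\TV(u-v)\,\|u-v\|_K .
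\]
If $u,v$ are scalar, bounded below by $b>0$ on $I$ and of mass $M$ there, then their restrictions to $I$ satisfy $W_p(u,v)\leq M^{1/p}b^{-1}\|u-v\|_K$ for $1\leq p\leq\infty$.
\end{lemma}

\begin{proof}
The first bound is immediate, and the second follows from an integration by parts. For the third, let $U,\tilde U$ be the primitives of $u,v$ on $I$. If $U(x)=\tilde U(y)$, then
\[
b|x-y|\leq|U(x)-U(y)|=|\tilde U(y)-U(y)|\leq\|u-v\|_K.\qedhere
\]
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $f$ be smooth and strictly hyperbolic near $u^*$. There are constants $\delta_0,N_0,C>0$ with the following properties.
\begin{itemize}
\item[(i)] If $u_0,v_0\in\D_{\delta_0}$ and $u_0-v_0\in L^1$, then
\begin{equation}\label{eq:stab}
\|S^\epsilon_tu_0-S^\epsilon_tv_0\|_K\leq C\|u_0-v_0\|_K\qquad\text{for all }t\geq0,\ \epsilon\geq0 .
\end{equation}
\item[(ii)] Assume \eqref{eq:H}, let $u_0\in\D_{\delta_0}$ be constant on each side of $[0,L]$, and let $N\geq N_0$. The method of Section~\ref{sec:method} is defined for all $t\geq0$. It never holds more than $CN\log N$ fronts, and it performs at most $CN^4\log N$ operations (T), (S), (C) in total. With $u(t)=S_tu_0$,
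\begin{align}
\|u(t)-u^N(t)\|_K+\|u(t)-u^N(t)\|_{L^2}^2&\leq C(L+t)\,\frac{\log N}{N^2},\label{eq:rateK}\\
W_1\big(u(t),u^N(t)\big)&\leq C(L+t)^2\,\frac{\log N}{N^2}.\label{eq:rateW}
\end{align}
\item[(iii)] If in addition the $j$th component of $u^*$ is positive, then the $j$th components of $u$ and $u^N$, restricted to $I_t$, satisfy
\[
W_p\big(u_j(t),u^N_j(t)\big)\leq C(L+t)^{1+1/p}\,\frac{\log N}{N^2},\qquad 1\leq p\leq\infty .
\]
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) is Theorem~\ref{thm:stab}. The bounds on the numbers of fronts and operations are in Proposition~\ref{prop:count}, and Theorem~\ref{thm:rate} gives $\|u(t)-w(t)\|_K\leq C(L+t)N^{-2}\log N$. Since $|m(t)|\leq\|u(t)-w(t)\|_K$, the correction in \eqref{eq:output} at most doubles this error, and its height is $O(N^{-2}\log N)$. Hence $\TV(u(t)-u^N(t))\leq C$, and in case (iii) both $u_j$ and $u^N_j$ are at least $u^*_j/2$. The remaining estimates follow from Lemma~\ref{lem:dist}.
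\end{proof}

\begin{remark}[Optimality]
Suppose that a component of $u(t)$ is $C^1$ with nonvanishing derivative on a compact interval, as happens inside a rarefaction wave. Let $v$ be piecewise constant with $P$ jumps. On a subinterval of length $d$ where $v$ is constant, that component of the primitive of $u-v$ is uniformly convex or concave, so its $L^1$ norm is at least $cd^3$, with $c$ depending on $u(t)$. Summing over at most $P+1$ subintervals shows that the errors in $W_1$ and in $\|\cdot\|_K$ are at least $c(P+1)^{-2}$. Thus \eqref{eq:rateK} and \eqref{eq:rateW} are optimal up to logarithms.
\end{remark}

\section{Stability in the Kolmogorov distance}\label{sec:stab}

Hypothesis \eqref{eq:H} is not used in this section. Until Theorem~\ref{thm:stab} we take $\epsilon=1$ and let $u$ solve
\[
u_t+A(u)u_x=u_{xx},
\]
with initial value a mollification of an element of $\D_\delta$. Then $|u-u^*|\leq C\delta$, and all derivatives of $u$ are bounded on $\R\times[0,T]$ for every $T$. The number $\delta$ is small, and the constants do not depend on it.

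As in \cite{Tad91,NT92} and in Evans' nonlinear adjoint method \cite{Eva10}, we argue by duality. For a row vector $\psi\in C_c^\infty(\R)$, let $\phi$ solve
\begin{equation}\label{eq:adj}
\phi_t+\phi_xA(u)+\phi_{xx}=0\quad(0<t<T),\qquad \phi(T)=\psi .
\end{equation}
It is smooth and decays rapidly in $x$, together with its derivatives. The goal is a bound on $\|\phi_x(t)\|_{L^1}$ which is independent of $T$.

If $\phi_x$ is expanded in the left eigenvectors of $A(u)$, the components are coupled through their first derivatives. We remove this coupling exactly, using a basis which depends nonlocally on $u$. The remaining terms are absorbed by weights. Diagonalization and transversal weights are familiar from Goodman's work on a single viscous shock \cite{Goo86}, and similar weights appear in \cite{BLY99}. The basis is obtained by the standard perturbation argument for exponential dichotomies \cite{Cop78}.

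The structural information on $u$ that we need is the gradient decomposition of \cite{BB05}. It is stated there in (3.3)--(3.4) and constructed in Sections~4--5, and the source terms are bounded in Section~10.

\begin{theorem}[Bianchini--Bressan]\label{thm:dec}
There is a time $t_0\leq C\delta^{-2}$ such that for $t\geq t_0$ one can write
\[
u_x=\sum_{j=1}^nv_j\tilde r_j,\qquad v_{j,t}+(\tilde\lambda_jv_j)_x-v_{j,xx}=g_j ,
\]
where the scalar functions $v_j$ are locally Lipschitz and
\[
|v_j|\leq C\min\{|u_x|,\delta\},\qquad |\tilde r_j-r_j(u)|+|\tilde\lambda_j-\lambda_j(u)|\leq C|v_j|,\qquad \int_{t_0}^\infty\|g_j(t)\|_{L^1}\,dt\leq C\delta .
\]
\end{theorem}

A star denotes evaluation at $u^*$, and the rows $l_i^*$ form the basis dual to the $r_j^*$. Fix $\kappa\in(0,1]$ such that $|\lambda^*_i-\lambda^*_j|\geq6\kappa$ for $i\neq j$. We use the notation
\[
k(x)=e^{-\kappa|x|},\qquad \M g=g+k*g,\qquad \Lc=\partial_t+c\,\partial_x-\partial_{xx},
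\]
where convolutions are in $x$. In this section $c$ denotes a real parameter.

\begin{lemma}\label{lem:frame}
For each $i$ there are a row vector $\ell_i(x,t)$ and a scalar $\mu_i(x,t)$, smooth with bounded derivatives on $\R\times[0,T]$, such that $|\ell_i-l_i^*|+|\mu_i-\lambda_i^*|\leq C\delta$ and
\begin{align}
2\ell_{i,x}&=\ell_i\big(\mu_i-A(u)\big),\label{eq:frame}\\
|\mu_i-\lambda_i(u)|^2&\leq C\,k*|u_x|^2,\label{eq:mu}\\
|\Lc\ell_i|&\leq C\,k*\big(|(c-A(u))u_x|+|u_x|^2\big)\qquad\text{for every }c\in\R.\label{eq:Lell}
\end{align}
\end{lemma}

\begin{proof}
Let $Y$ be the span of the $l_j^*$, $j\neq i$. We seek $\ell_i=l_i^*+y$ with $y\in Y$, and put $\mu_i=\ell_iA(u)r_i^*$. The right-hand side of \eqref{eq:frame} then annihilates $r_i^*$, so \eqref{eq:frame} is an equation $y_x=G(u,y)$ in $Y$. Here $G$ is smooth and $G(u^*,0)=0$. The linear map $B=D_yG(u^*,0)$ has the eigenvectors $l_j^*$, $j\ne i$, with eigenvalues $(\lambda_i^*-\lambda_j^*)/2$. Hence $\partial_x-B$ is invertible on bounded functions, and its inverse is convolution with a kernel $\Gamma$ satisfying $|\Gamma|\leq Ck^3$.

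For fixed $t$, the map $y\mapsto\Gamma*(G(u,y)-By)$ is a contraction on a ball of radius $C\delta$ in $C_b(\R;Y)$. Let $y$ be its fixed point. By the implicit function theorem, $y$ depends smoothly on $u(\cdot,t)\in C_b$, and this dependence commutes with translations. So $y$ is smooth in $(x,t)$, with bounded derivatives.

Suppose that $z$ and $b$ are bounded and $z_x=D_yG(u,y)z+b$. Then $|z|\leq Ck^3*(\delta|z|+|b|)$. Since $k^3*k^2\leq Ck^2$, iteration gives
\begin{equation}\label{eq:dich}
|z|\leq C\,k^2*|b| .
\end{equation}
We apply this first to $z=y_x$, with $b=D_uG\,u_x$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:yx}
|y_x|^2\leq C\,k^2*|u_x|^2 .
\end{equation}
Multiplying \eqref{eq:frame} by $r_i(u)$ gives $(\mu_i-\lambda_i(u))\,\ell_ir_i(u)=2y_xr_i(u)$. As $\ell_ir_i(u)\geq1/2$, this proves \eqref{eq:mu}.

Next we apply \eqref{eq:dich} to $z=\Lc y$. By the chain rule,
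\[
b=D_uG\,\Lc u-D^2G\big[(u_x,y_x),(u_x,y_x)\big],\qquad \Lc u=(c-A(u))u_x .
\]
Now \eqref{eq:Lell} follows from \eqref{eq:yx} and the bound $k^2*k^2\leq Ck$.
\end{proof}

For $t\geq t_0$ define
\[
d_i=|u_x|^2+\sum_{j\neq i}|v_j| .
\]
The $i$-waves enter $d_i$ only quadratically. The next lemma shows that $\M d_i$ controls the right-hand side of \eqref{eq:Lell} when $c$ is the local value of $\mu_i$.

\begin{lemma}\label{lem:frozen}
Fix a point $(x,t)$ with $t_0\leq t\leq T$, and let $c=\mu_i(x,t)$. Then, at this point,
\[
\M\big(|(c-A(u))u_x|\big)\leq C\,\M d_i .
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:dec}, $u_x=v_ir_i(u)+O(d_i)$, so $|(\lambda_i(u)-A(u))u_x|\leq Cd_i$. At any point $\xi\in\R$ we therefore have, using \eqref{eq:mu},
\begin{align*}
|(c-A(u))u_x|(\xi)&\leq Cd_i(\xi)+|c-\lambda_i(u(\xi))|^2\\
&\leq C\big(d_i(\xi)+(k*d_i)(x)+|u(\xi)-u(x)|^2\big).
\end{align*}
We use this at $\xi=x$, and also integrate it against $k(x-\xi)$. The last term is handled by
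\[
\int_\R k(x-\xi)\,|u(\xi)-u(x)|^2\,d\xi\leq\frac4{\kappa^2}\,(k*|u_x|^2)(x),
\]
which follows on each side of $x$ from an integration by parts and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:weight}
For each $i$ there is a continuous function $\Omega_i$, Lipschitz in $x$, with $\delta\leq\Omega_i\leq C\delta$ and
\begin{equation}\label{eq:weight}
\Omega_{i,t}+\mu_i\Omega_{i,x}-\Omega_{i,xx}\geq\M d_i
\end{equation}
in the sense of distributions on $\R\times(t_0,T)$.
\end{lemma}

\begin{proof}
Set
\[
\Theta=C_0\delta-\sum_{j<i}\int_x^\infty|v_j|\,d\xi-\sum_{j>i}\int_{-\infty}^x|v_j|\,d\xi+\sum_{j\neq i}\int_{t_0}^t\|g_j(s)\|_{L^1}\,ds-|u-u^*|^2 .
\]
For a suitable constant $C_0$ we have $\delta\leq\Theta\leq C\delta$. Kato's inequality states that
\[
|v_j|_t+(\tilde\lambda_j|v_j|)_x-|v_j|_{xx}\leq|g_j| .
\]
It may be integrated over half-lines, because $v_j(t)$ is bounded in $L^1$. We obtain $\Theta_t-\Theta_{xx}\geq q_0$ and $\Theta_x=q_1$, where
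\begin{align*}
q_0&=-\sum_{j\neq i}\sgn(i-j)\,\tilde\lambda_j|v_j|+2(u-u^*)\cdot A(u)u_x+2|u_x|^2,\\
q_1&=\sum_{j\neq i}\sgn(i-j)\,|v_j|-2(u-u^*)\cdot u_x .
\end{align*}
If $|c-\lambda_i^*|\leq\kappa$, then $\sgn(i-j)(c-\tilde\lambda_j)\geq2\kappa$ everywhere, for all $j\neq i$. Hence
\[
q_0+cq_1\geq2\kappa d_i-C\delta\,|(c-A(u))u_x| .
\]
Apply the positive operator $\M$, evaluate at $(x,t)$, and only then choose $c=\mu_i(x,t)$. By Lemma~\ref{lem:frozen},
\[
\M q_0+\mu_i\,\M q_1\geq(2\kappa-C\delta)\,\M d_i\geq\kappa\,\M d_i .
\]
Since $\M$ commutes with derivatives, $\Omega_i=\kappa^{-1}\M\Theta$ has the required properties.
\end{proof}

We can now bound the total variation of the dual solution.

\begin{proposition}\label{prop:adj}
If $\delta$ is small, then for every $T>0$ the solution of \eqref{eq:adj} satisfies
\[
\|\phi_x(t)\|_{L^1}\leq C\|\psi'\|_{L^1},\qquad 0\leq t\leq T .
\]
\end{proposition}

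\begin{proof}
The row vector $p=\phi_x$ solves $p_t+(pA(u))_x+p_{xx}=0$. The $\ell_i$ form a basis close to the $l_i^*$, so we can write $p=\sum_ip_i\ell_i$, with $\sum_i|p_i|$ comparable to $|p|$. By \eqref{eq:frame}, $pA(u)=\sum_ip_i(\mu_i\ell_i-2\ell_{i,x})$. When we substitute this, the terms $p_{i,x}\ell_{i,x}$ cancel, and what remains is
\[
\sum_iR_i\ell_i=-\sum_ip_i\big(\ell_{i,t}+\mu_i\ell_{i,x}-\ell_{i,xx}\big),\qquad R_i:=p_{i,t}+(\mu_ip_i)_x+p_{i,xx} .
\]
Thus \eqref{eq:Lell} and Lemma~\ref{lem:frozen} give
\begin{equation}\label{eq:source}
\sum_i|R_i|\leq C\sum_i|p_i|\,\M d_i\qquad\text{for }t\geq t_0 .
\end{equation}

Suppose that $t_0\leq s<T$. For $\eta>0$ the function $P=(p_i^2+\eta^2)^{1/2}-\eta$ is smooth, nonnegative and rapidly decaying, and
\[
P_t+(\mu_iP)_x+P_{xx}\geq-|R_i|-|\mu_{i,x}|\min\{\eta,|p_i|\} .
\]
We test \eqref{eq:weight} with $P$ on $\R\times(s,T)$ and let $\eta\to0$. This yields
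\[
\int_\R|p_i|\Omega_i\,dx\,\Big|_{t=s}^{t=T}\geq\int_s^T\!\!\int_\R\big(|p_i|\,\M d_i-|R_i|\,\Omega_i\big)\,dx\,dt .
\]
Sum over $i$. By \eqref{eq:source} and $\Omega_i\leq C\delta$, the sum of the right-hand sides is nonnegative when $\delta$ is small. Since $\delta\leq\Omega_i\leq C\delta$, we conclude that $\|p(s)\|_{L^1}\leq C\|p(T)\|_{L^1}$.

It remains to consider $s\leq t_1:=\min\{t_0,T\}$. We write the equation as
\[
p_t+(pA^*)_x+p_{xx}=\big(p(A^*-A(u))\big)_x .
\]
The left-hand side decouples into backward heat operators with constant drifts. By Duhamel's formula,
\[
\|p(s)\|_{L^1}\leq C\|p(t_1)\|_{L^1}+C\delta\int_s^{t_1}\frac{\|p(\tau)\|_{L^1}}{\sqrt{\tau-s}}\,d\tau .
\]
As $\delta^2t_1\leq C$, the singular Gr\"onwall inequality gives $\|p(s)\|_{L^1}\leq C\|p(t_1)\|_{L^1}$.
\end{proof}

\begin{theorem}\label{thm:stab}
There is $\delta_1>0$ such that \eqref{eq:stab} holds for all $u_0,v_0\in\D_{\delta_1}$ with $u_0-v_0\in L^1$.
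\end{theorem}

\begin{proof}
First let $\epsilon=1$, and mollify both data with the same kernel. This increases neither the total variation nor $\|u_0-v_0\|_K$. For $\theta\in[0,1]$, let $u^\theta$ be the solution with initial value $u_0+\theta(v_0-u_0)\in\D_{\delta_1}$. Its derivative $z=\partial_\theta u^\theta$ solves
\[
z_t+(A(u^\theta)z)_x=z_{xx},\qquad z(0)=v_0-u_0 .
\]
If $\phi$ solves \eqref{eq:adj} with $u=u^\theta$, then $\int\phi z\,dx$ is constant in time. An integration by parts and Proposition~\ref{prop:adj} give
\[
\Big|\int_\R\psi\,z(T)\,dx\Big|=\Big|\int_\R\phi(0)(v_0-u_0)\,dx\Big|\leq C\|\psi'\|_{L^1}\|u_0-v_0\|_K .
\]
Integrate in $\theta$, and let $\psi$ tend to a unit vector times $\one_{[a,b]}$, keeping $\|\psi'\|_{L^1}=2$. We find, for $\epsilon=1$,
\[
\Big|\int_a^b\big(S^\epsilon_Tu_0-S^\epsilon_Tv_0\big)\,dx\Big|\leq C\|u_0-v_0\|_K .
\]
By $L^1$ stability the mollification can be removed. The change of variables $(x,t)\mapsto(\epsilon x,\epsilon t)$ preserves $\D_{\delta_1}$ and multiplies both sides by $\epsilon$, so the estimate holds for every $\epsilon>0$ with the same constant. By Theorem~\ref{thm:BB} it also holds for $\epsilon=0$. Finally, let $a\to-\infty$.
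\end{proof}

\begin{remark}[Stability in $W_1$]
If $u_0-v_0$ has integral zero and support in $[0,L]$, then $\|u_0-v_0\|_K^2\leq2\|u_0-v_0\|_{L^\infty}W_1(u_0,v_0)$. Theorem~\ref{thm:stab} and Lemma~\ref{lem:dist} therefore give
\[
W_1(S_tu_0,S_tv_0)\leq C(L+t)\,W_1(u_0,v_0)^{1/2}.
\]
By \eqref{eq:burgers}, the exponent $1/2$ cannot be improved.
\end{remark}

\section{The convergence rate of front tracking}\label{sec:rate}

We first turn Theorem~\ref{thm:stab} into an a posteriori estimate, following the $L^1$ error formula of \cite[Thm.~2.9]{Bre00}. Consider a front with left state $u_\alpha$, jump $J_\alpha$ and speed $s_\alpha$. Let $\eta_\alpha$ be the $L^1$ distance, after one unit of time, between this moving step and the exact solution of its Riemann problem. Let
\[
\zeta_\alpha=|f(u_\alpha+J_\alpha)-f(u_\alpha)-s_\alpha J_\alpha|
\]
be its Rankine--Hugoniot defect. In $L^1$ the errors $\eta_\alpha$ have to be added. Here only the largest one counts.

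\begin{proposition}\label{prop:post}
There is $\delta_2>0$ such that the following holds for every strictly hyperbolic $f$, with $\delta_2$ depending on $f$ and $u^*$. Let $w(s)\in\D_{\delta_2}$ be piecewise constant, with $w(0-)=w_0$. Suppose that, except at finitely many times $\tau_m\geq0$, it consists of finitely many fronts at distinct positions moving with constant speeds. At the times $\tau_m$ it may change by an integrable function. Then
\[
\|w(t+)-S_tw_0\|_K\leq C\sum_{\tau_m\leq t}\|w(\tau_m+)-w(\tau_m-)\|_K+C\int_0^t\Big(\max_\alpha\eta_\alpha+\sum_\alpha\zeta_\alpha\Big)\,ds .
\]
\end{proposition}

\begin{proof}
Choose $\delta_2$ so that $S_\tau\D_{\delta_2}\subset\D_{\delta_1}$ for all $\tau\geq0$, and set $Z(s)=S_{t-s}w(s)$. By Theorem~\ref{thm:stab}, the jumps of $Z$ at the times $\tau_m$ are bounded by the first sum. Between these times $Z$ is Lipschitz in $L^1$, and
\[
\|Z(s+\tau)-Z(s)\|_K\leq C\|w(s+\tau)-S_\tau w(s)\|_K .
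\]
For small $\tau$, the difference on the right is a sum of functions supported in disjoint intervals, one for each front. By self-similarity and conservation, the function belonging to $\alpha$ has $L^1$ norm $\tau\eta_\alpha$ and an integral of length $\tau\zeta_\alpha$. A half-line cuts through at most one of the intervals. So the right-hand side is at most $C\tau(\max_\alpha\eta_\alpha+\sum_\alpha\zeta_\alpha)$, and integration in $s$ completes the proof.
\end{proof}

From now on we assume \eqref{eq:H} and consider the method of Section~\ref{sec:method}. Put $\Lambda=\log N$. Along with $V=\sum_\alpha|J_\alpha|$ we follow the quantities
\[
E=\sum_\alpha e_\alpha,\qquad Q=\sum_{\alpha<\beta,\ i_\alpha\geq i_\beta}|J_\alpha||J_\beta|,\qquad H=\sum_\alpha F(a_\alpha),\quad F(a)=a\log\frac1a .
\]
Here $Q$ is a version of Glimm's interaction potential \cite{Gli65}. The entropy $H$ of the sizes will limit the amount of thinning. We write $\Delta$ for the change of a quantity in one operation.

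\begin{lemma}\label{lem:ops}
There is $C_1\geq1$ such that the following holds when $V$ is small and $N$ is large.
\begin{itemize}
\item[(C)] In a collision, with $q=|J_\alpha||J_\beta|$,
\[
\Delta V\leq0,\qquad\Delta E\leq C_1q,\qquad\Delta Q\leq-q,\qquad\Delta H\leq0 .
\]
\item[(S)] A splitting, with $e=e_\alpha$, creates at most $n+e/h$ new fronts, and
\[
\Delta V\leq C_1e,\qquad\Delta E=-e,\qquad\Delta Q\leq C_1Ve,\qquad\Delta H\leq C_1\Lambda e .
\]
\item[(T)] In a thinning, with $b$ the sum of the sizes of the $N$ deleted fronts,
\[
\Delta V\leq0,\qquad\Delta E\leq C_1hb,\qquad\Delta Q\leq C_1hb,\qquad\Delta H\leq-(1-\log2)\,b .
\]
\end{itemize}
Collisions and splittings do not change the function $w$. A thinning at time $t$ satisfies
\begin{equation}\label{eq:thin}
\|\Delta w\|_K\leq2|I_t|\,h^2b .
\end{equation}
\end{lemma}

\begin{proof}
Since $\sigma$ is $C^2$ and $\sigma(u,0)=0$, we have for $0\leq\theta\leq1$
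\begin{align}
|\sigma(u,J)-\sigma(u',J)|&\leq C|J||u-u'|,\label{eq:s1}\\
|\sigma(u,J+\theta J')-\sigma(u,J)-\theta\sigma(u,J')|&\leq C|J'|\big(|J|+(1-\theta)|J'|\big).\label{eq:s2}
\end{align}
The excess is a Lipschitz function of the strengths. The function $F$ is increasing, concave and subadditive on $(0,1/3)$. On $[\rho,1/3)$ it satisfies $F(a)\leq3\Lambda a$ and $F'(a)\leq3\Lambda$.

\emph{Collision.} The bounds on $V$, $Q$ and $H$ follow from the triangle inequality and the properties of $F$. In an exchange, the left state of each of the two fronts changes by the jump of the other, so $\Delta E\leq Cq$ by \eqref{eq:s1}.

In a merger of two fronts of family $i$, the resulting strengths are $\sigma^\alpha+\sigma^\beta+O(q)$, by \eqref{eq:s1} and \eqref{eq:s2}. It therefore suffices to check that, for a genuinely nonlinear field,
\[
(\sigma^\alpha_i+\sigma^\beta_i-h)^+\leq(\sigma^\alpha_i-h)^++(\sigma^\beta_i-h)^+ .
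\]
This is clear unless both strengths are positive. In that case, recall that collisions are performed only when every excess is at most $\rho$. So both strengths are at most $2h$, and both jumps have the form $\sigma_ir_i(u_\beta)+O(\sigma_i^2+\rho)$. Expanding \eqref{eq:speed} around the middle state $u_\beta$, we get
\[
0\geq s_\beta-s_\alpha=\tfrac12\nabla\lambda_i(u_\beta)\cdot(J_\alpha+J_\beta)+O\big(|J_\alpha|^2+|J_\beta|^2\big)\geq c(\sigma^\alpha_i+\sigma^\beta_i)-C\rho .
\]
Hence $\sigma_i^\alpha+\sigma_i^\beta\leq C\rho\leq h$, and the inequality holds.

\emph{Splitting.} The outgoing fronts have zero excess, and the other fronts are unaffected. So $\Delta E=-e$. The absolute strengths of the new fronts add up to exactly $e$, and their number is at most $n+e/h\leq(n+1)e/\rho$. Their sizes therefore add up to at most $Ce$. The total jump is preserved, so $J_\alpha$ changes by at most $Ce$. Since $e\leq CV$, the bounds on $V$, $Q$ and $H$ follow.

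\emph{Thinning.} Clearly $\Delta V\leq0$. The selected triples span disjoint blocks of the list, and the total jump in each block is preserved. We may thus treat one triple $\alpha<\beta<\gamma$ at a time. By \eqref{eq:good}, the jumps in its block have total length at most $hV$.

The left states in the block change by at most $|J_\beta|$. By \eqref{eq:s1}, the excesses of the fronts other than $\alpha,\beta,\gamma$ change by at most $Ch|J_\beta|$ in total. By \eqref{eq:s1} and \eqref{eq:s2}, the strengths of $\alpha$ and $\gamma$ become
\[
\sigma^\alpha+(1-\theta)\sigma^\beta+O(h|J_\beta|)\qquad\text{and}\qquad\sigma^\gamma+\theta\sigma^\beta+O(h|J_\beta|).
\]
These vectors have length at most $ChV\leq h$, so the last term in the definition of the excess vanishes for them. As the three fronts have the same family, $E$ increases by at most $Ch|J_\beta|$.

To estimate $Q$, divide $\beta$ into two fronts with jumps $(1-\theta)J_\beta$ and $\theta J_\beta$, move them next to $\alpha$ and $\gamma$, and merge. Their order relative to fronts outside the block does not change, and merging does not increase $Q$. So $Q$ increases by at most $Ch|J_\beta|$.

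Within a class, $a_\alpha,a_\gamma\geq a_\beta/2$. Hence $F'(a_\alpha)$ and $F'(a_\gamma)$ are at most $\log(2/a_\beta)-1$. By concavity, the change in $H$ is at most
\[
(1-\theta)a_\beta F'(a_\alpha)+\theta a_\beta F'(a_\gamma)-F(a_\beta)\leq-(1-\log2)\,a_\beta .
\]
Summing over the $N$ triples gives the bounds in (T).

Finally, $\Delta w$ equals $(1-\theta)J_\beta$ on $(x_\alpha,x_\beta)$ and $-\theta J_\beta$ on $(x_\beta,x_\gamma)$. Its integral over $(x_\alpha,x_\gamma)$ is zero by the choice of $\theta$. These intervals do not overlap for different triples, so \eqref{eq:good} gives $\|\Delta w\|_K\leq h|I_t|\max_\beta|J_\beta|$. The sizes of the $N$ deleted fronts differ by a factor of at most two, whence $\max_\beta|J_\beta|\leq2hb$. This proves \eqref{eq:thin}.
\end{proof}

\begin{proposition}\label{prop:count}
Let $u_0\in\D_{\delta_0}$ and $N\geq N_0$, with $\delta_0$ small and $N_0$ large. Then the method is defined for all $t\geq0$, and $w(t)\in\D_{\delta_2}$. The list never contains more than $CN\Lambda$ fronts, and there are at most $CN^4\Lambda$ operations. Moreover,
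\begin{equation}\label{eq:sums}
\sum_{\rm splittings}e\leq1,\qquad\sum_{\rm thinnings}b\leq4\Lambda .
\end{equation}
\end{proposition}

\begin{proof}
Consider
\[
\Upsilon=V+4C_1E+5C_1^2Q+H/\Lambda .
\]
The initial list has at most $2N+1$ fronts, so initially $\Upsilon\leq C(\delta_0+N^{-2})$. Suppose that $V$ is small, with $5C_1^2V\leq1$. By Lemma~\ref{lem:ops},
\begin{align*}
\Delta\Upsilon&\leq(4C_1^2-5C_1^2)\,q\leq0&&\text{in a collision},\\
\Delta\Upsilon&\leq(C_1-4C_1+5C_1^3V+C_1)\,e\leq-e&&\text{in a splitting},\\
\Delta\Upsilon&\leq\big(9C_1^3h-(1-\log2)/\Lambda\big)\,b\leq-b/(4\Lambda)&&\text{in a thinning}.
\end{align*}
In the last line we used $1-\log2>1/4$ and the fact that $h\Lambda$ is small. The motion of the fronts does not change $\Upsilon$. Since $V\leq\Upsilon$, induction shows that $\Upsilon$ never increases and $V$ stays small. This gives $w\in\D_{\delta_2}$ and \eqref{eq:sums}.

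All sizes lie in $[\rho,1]$, so there are at most $C\Lambda$ classes. Only a splitting lengthens the list. It takes place only when every class has fewer than $9N$ members, and it adds at most $n+N$ fronts. So the list never has more than $CN\Lambda$ members.

Each splitting has $e>\rho$ and creates at most $(n+1)e/\rho$ fronts. By \eqref{eq:sums}, there are at most $N^3$ splittings, and at most $CN^3$ fronts ever exist. The latter number also bounds the number of mergers and thinnings.

To count the exchanges, consider the number of pairs $\alpha<\beta$ with $i_\alpha>i_\beta$. It is zero at the start, drops by one in each exchange, and does not increase in a merger or a thinning. Each new front raises it by at most $CN\Lambda$. Hence there are at most $CN^4\Lambda$ exchanges. The total number of operations is therefore finite, and the construction extends to all times.
\end{proof}

\begin{theorem}\label{thm:rate}
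Under the assumptions of Proposition~\ref{prop:count},
\[
\|S_tu_0-w(t)\|_K\leq C(L+t)\,\frac{\log N}{N^2}\qquad\text{for all }t\geq0 .
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:stab} and \eqref{eq:init}, $\|S_tu_0-S_tw_0\|_K\leq CLh^2$. It remains to bound the two terms in Proposition~\ref{prop:post}. By \eqref{eq:thin} and \eqref{eq:sums},
\[
\sum_{\tau_m\leq t}\|w(\tau_m+)-w(\tau_m-)\|_K\leq8|I_t|\,h^2\Lambda .
\]

While the fronts are moving, each has excess at most $\rho$. Consider first a front of family $i$ with zero excess. If it is a shock or a contact discontinuity, then \eqref{eq:speed} is its exact speed, and $\eta_\alpha=\zeta_\alpha=0$. Otherwise it is a rarefaction of strength $\sigma\in(0,h]$. Put $\omega(\tau)=\Psi_i(\tau)(u_\alpha)$. The averaged matrix in \eqref{eq:speed} equals $A(\omega(\sigma/2))+O(\sigma^2)$, so $s_\alpha=\lambda_i(\omega(\sigma/2))+O(\sigma^2)$. Hence $\eta_\alpha\leq C\sigma^2$ and, by the midpoint rule,
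\[
\zeta_\alpha=\Big|\int_0^\sigma\big(\lambda_i(\omega(\tau))-s_\alpha\big)\,r_i(\omega(\tau))\,d\tau\Big|\leq C\sigma^3 .
\]

A front with excess at most $\rho$ differs from one with zero excess by a change of order $\rho$ in its right state. This changes $s_\alpha$ and $\zeta_\alpha$ by $O(\rho)$. By $L^1$ stability and finite propagation speed, it also changes $\eta_\alpha$ by $O(\rho)$. Since there are at most $CN\Lambda$ fronts,
\[
\max_\alpha\eta_\alpha+\sum_\alpha\zeta_\alpha\leq C\big(h^2+h^2V+N\Lambda\rho\big)\leq Ch^2\Lambda .
\]
Proposition~\ref{prop:post} now gives the result.
\end{proof}

\begin{remark}[The classical algorithm]
Proposition~\ref{prop:post} also applies to front tracking with non-physical fronts \cite[Ch.~7]{Bre00}. Suppose that rarefaction fronts have strength $O(\Dx)$, that physical fronts move with the speed \eqref{eq:speed} up to $O(\Dx^2)$, and that non-physical fronts have total strength $O(\Dx^2)$. The computation above then gives $\|w(t)-S_tw_0\|_K\leq Ct\Dx^2$, with no logarithm. It gives no bound on the number of fronts, which is the purpose of thinning.
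\end{remark}

\section{Concluding remarks}\label{sec:conclude}

The maximum norm estimate for primitives, which for a scalar law comes from a comparison principle, holds up to a constant for small BV solutions of every strictly hyperbolic system. Because of it, conservative errors made at the same time in different places do not add up. We used this twice: for the rarefaction fronts, and for the removal of fronts.

Our method is of second order, up to logarithms, in the number of fronts. We have not shown that it is of second order in computational work. The bound $CN^4\log N$ allows every new front to cross the whole list before it is removed, whereas a finite volume scheme on $N$ cells needs $O(N^2)$ steps. We do not know whether the error $N^{-2}$ can be reached with about $N^2$ operations for all small BV data, or whether the logarithms in Theorem~\ref{thm:main} are necessary.

Theorem~\ref{thm:stab} and Proposition~\ref{prop:post} do not require \eqref{eq:H}, but the algorithm does. Without \eqref{eq:H} a large shock may split and recombine many times, and the functional in Proposition~\ref{prop:count} would have to be replaced. Finally, as in the $L^1$ theory of general systems, all our estimates rely on the smallness of the total variation.

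\begin{thebibliography}{99}
\small

\bibitem{BB05} S.~Bianchini and A.~Bressan. Vanishing viscosity solutions of nonlinear hyperbolic systems. \emph{Ann. of Math.}, 161:223--342, 2005.

\bibitem{BF69} C.~K. Birdsall and D.~Fuss. Clouds-in-clouds, clouds-in-cells physics for many-body plasma simulation. \emph{J. Comput. Phys.}, 3:494--511, 1969.

\bibitem{BBL05} F.~Bolley, Y.~Brenier and G.~Loeper. Contractive metrics for scalar conservation laws. \emph{J. Hyperbolic Differ. Equ.}, 2:91--107, 2005.

\bibitem{Bre92} A.~Bressan. Global solutions of systems of conservation laws by wave-front tracking. \emph{J. Math. Anal. Appl.}, 170:414--432, 1992.

\bibitem{Bre00} A.~Bressan. \emph{Hyperbolic Systems of Conservation Laws. The One-Dimensional Cauchy Problem}. Oxford University Press, 2000.

\bibitem{BCP00} A.~Bressan, G.~Crasta and B.~Piccoli. Well-posedness of the Cauchy problem for $n\times n$ systems of conservation laws. \emph{Mem. Amer. Math. Soc.}, 146(694), 2000.

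\bibitem{BLY99} A.~Bressan, T.-P. Liu and T.~Yang. $L^1$ stability estimates for $n\times n$ conservation laws. \emph{Arch. Ration. Mech. Anal.}, 149:1--22, 1999.

\bibitem{BM98} A.~Bressan and A.~Marson. Error bounds for a deterministic version of the Glimm scheme. \emph{Arch. Ration. Mech. Anal.}, 142:155--176, 1998.

\bibitem{CDL06} J.~A. Carrillo, M.~Di Francesco and C.~Lattanzio. Contractivity of Wasserstein metrics and asymptotic profiles for scalar conservation laws. \emph{J. Differential Equations}, 231:425--458, 2006.

\bibitem{Cop78} W.~A. Coppel. \emph{Dichotomies in Stability Theory}. Lecture Notes in Mathematics 629, Springer, 1978.

\bibitem{Daf72} C.~M. Dafermos. Polygonal approximations of solutions of the initial value problem for a conservation law. \emph{J. Math. Anal. Appl.}, 38:33--41, 1972.

\bibitem{DiP76} R.~J. DiPerna. Global existence of solutions to nonlinear hyperbolic systems of conservation laws. \emph{J. Differential Equations}, 20:187--212, 1976.

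\bibitem{Eva10} L.~C. Evans. Adjoint and compensated compactness methods for Hamilton--Jacobi PDE. \emph{Arch. Ration. Mech. Anal.}, 197:1053--1088, 2010.

\bibitem{FS16} U.~S. Fjordholm and S.~Solem. Second-order convergence of monotone schemes for conservation laws. \emph{SIAM J. Numer. Anal.}, 54:1920--1945, 2016.

\bibitem{Gli65} J.~Glimm. Solutions in the large for nonlinear hyperbolic systems of equations. \emph{Comm. Pure Appl. Math.}, 18:697--715, 1965.

\bibitem{Goo86} J.~Goodman. Nonlinear asymptotic stability of viscous shock profiles for conservation laws. \emph{Arch. Ration. Mech. Anal.}, 95:325--344, 1986.

\bibitem{HR15} H.~Holden and N.~H. Risebro. \emph{Front Tracking for Hyperbolic Conservation Laws}. Second edition, Springer, 2015.

\bibitem{JR16} B.~Jourdain and J.~Reygner. A multitype sticky particle construction of Wasserstein stable semigroups solving one-dimensional diagonal hyperbolic systems with large monotonic data. \emph{J. Hyperbolic Differ. Equ.}, 13:441--602, 2016.

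\bibitem{KR02} K.~H. Karlsen and N.~H. Risebro. A note on front tracking and the equivalence between viscosity solutions of Hamilton--Jacobi equations and entropy solutions of scalar conservation laws. \emph{Nonlinear Anal.}, 50:455--469, 2002.

\bibitem{LX93} P.~G. LeFloch and Z.~Xin. Uniqueness via the adjoint problems for systems of conservation laws. \emph{Comm. Pure Appl. Math.}, 46:1499--1533, 1993.

\bibitem{Luc86} B.~J. Lucier. A moving mesh numerical method for hyperbolic conservation laws. \emph{Math. Comp.}, 46:59--69, 1986.

\bibitem{MP80} J.~I. Munro and M.~S. Paterson. Selection and sorting with limited storage. \emph{Theoret. Comput. Sci.}, 12:315--323, 1980.

\bibitem{NT92} H.~Nessyahu and E.~Tadmor. The convergence rate of approximate solutions for nonlinear scalar conservation laws. \emph{SIAM J. Numer. Anal.}, 29:1505--1519, 1992.

\bibitem{Ris93} N.~H. Risebro. A front-tracking alternative to the random choice method. \emph{Proc. Amer. Math. Soc.}, 117:1125--1139, 1993.

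\bibitem{RSS19} A.~M. Ruf, E.~Sande and S.~Solem. The optimal convergence rate of monotone schemes for conservation laws in the Wasserstein distance. \emph{J. Sci. Comput.}, 80:1764--1776, 2019.

\bibitem{Sol18} S.~Solem. Convergence rates of the front tracking method for conservation laws in the Wasserstein distances. \emph{SIAM J. Numer. Anal.}, 56:3648--3666, 2018. arXiv:1804.08311.

\bibitem{Tad91} E.~Tadmor. Local error estimates for discontinuous solutions of nonlinear hyperbolic equations. \emph{SIAM J. Numer. Anal.}, 28:891--906, 1991.

\bibitem{Vil03} C.~Villani. \emph{Topics in Optimal Transportation}. American Mathematical Society, 2003.

\end{thebibliography}

\end{document}
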